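# Normal subgroups in Zariski dense subgroups of the Cremona groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 3$. We show that a group of birational transformations of $\mathbb P^n_{\mathbf C}$ is acylindrically hyperbolic, and in particular not simple, as soon as its Zariski closure strictly contains $\mathrm{PGL}_{n+1}(\mathbf C)$. We also show that the special automorphism group of a complex affine variety is never simple. Both results come from a criterion, valid on any variety, for generic products of birational maps to have a contracting axis. The proof replaces the Picard–Manin space by a cone of heights on the function field.

## 1. Introduction

### 1.1. The Cremona group

Cantat and Lamy [CL] answered a question of Enriques by proving that $\mathrm{Bir}(\mathbb P^2_{\mathbf C})$ is not simple. They applied small cancellation theory to a hyperbolic space built from the Hodge index theorem. Their method also produces normal subgroups in all sufficiently large subgroups of the plane Cremona group [Ure]. In higher dimension the intersection form no longer provides such a space. We show that the conclusion nevertheless survives.

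**Main Theorem.** *Let $n\ge3$, and let $G$ be a subgroup of $\mathrm{Bir}(\mathbb P^n_{\mathbf C})$ whose Zariski closure strictly contains $\mathrm{PGL}_{n+1}(\mathbf C)$. Then $G$ is acylindrically hyperbolic. In particular, $G$ is not simple, and every countable group embeds in a quotient of $G$.*

The theorem applies to every Zariski dense subgroup, although the Cremona group is topologically simple [BZ]. It shows that $\mathrm{PGL}_{n+1}(\mathbf C)$ is the only simple group lying between $\mathrm{PGL}_{n+1}(\mathbf C)$ and $\mathrm{Bir}(\mathbb P^n_{\mathbf C})$. It also covers finitely generated groups, such as the group generated by $\mathrm{PGL}_{n+1}(\mathbf Z)$ and any one non-linear map.

**Remark 1.1. a.–** The plane case was extended to all fields by Lonjou [Lon]. For $n\ge3$, Blanc, Lamy and Zimmermann [BLZ] proved that $\mathrm{Bir}(\mathbb P^n_{\mathbf C})$ is not simple by constructing homomorphisms onto $\mathbf Z/2\mathbf Z$. Further quotients appear in [LS, BSY]. All these homomorphisms vanish on any group generated by conjugates of $\mathrm{PGL}_{n+1}(\mathbf C)$.

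**b.–** Zikas [Zik] wrote $\mathrm{Bir}(\mathbb P^3_{\mathbf C})$ as a free product, so this particular group was known to be acylindrically hyperbolic. His decomposition gives no information on subgroups of the factor containing $\mathrm{PGL}_4(\mathbf C)$.

### 1.2. Generic elements

An element $g$ of a group $\Gamma$ is **generalized loxodromic** if $\Gamma$ acts on a Gromov hyperbolic space in such a way that $g$ is loxodromic and weakly properly discontinuous (WPD). We use two known consequences.

- Every subgroup that contains $g$ and is not virtually cyclic is acylindrically hyperbolic [Osi, Theorem 1.2], hence SQ-universal [DGO].
- The normal closure in $\Gamma$ of a suitable power of $g$ is a free group [DGO].

**Theorem A.** *Let $n\ge3$, and let $f\in\mathrm{Bir}(\mathbb P^n_{\mathbf C})$ be non-linear. There are an integer $r$ and a dense Zariski open subset $U\subset\mathrm{PGL}_{n+1}(\mathbf C)^{2r}$ such that*
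$$g=l_1fl_2f^{-1}\cdots l_{2r-1}fl_{2r}f^{-1}$$
*is generalized loxodromic for all $(l_i)\in U$. Hence a power of $g$ generates a proper, free, normal subgroup of the Cremona group.*

The analogous plane statement in [CL] removes countably many subvarieties from the parameter space. Here the condition is open, and this is what allows countable groups in the Main Theorem.

### 1.3. Automorphisms of affine varieties

For an irreducible complex affine variety $Z$, let $\mathrm{SAut}(Z)$ be the group generated by all algebraic actions of the additive group on $Z$. It has an open orbit when $Z$ is flexible in the sense of [AFKKZ].

**Theorem B.** *The group $\mathrm{SAut}(Z)$ is never simple. It is acylindrically hyperbolic if its general orbits have dimension at least $3$. If moreover it has an open orbit, then every subgroup of $\mathrm{Bir}(Z)$ containing it is acylindrically hyperbolic.*

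Danilov [Dan] treated the affine plane. In dimension $3$, acylindrical hyperbolicity was proved for the tame automorphism groups of affine space [LP] and of $\mathrm{SL}_2$ [Mar], using complexes specific to these groups.

### 1.4. A criterion on arbitrary varieties

Let $X$ be a smooth complex projective variety of dimension $n$. A **family** parametrized by a variety $W$ is a birational self-map of $W\times X$ over $W$ that induces an isomorphism between two open sets, each of which projects onto $W$. We also write $W$ for its image in $\mathrm{Bir}(X)$. A subset of $\mathrm{Bir}(X)$ is Zariski closed if its preimage in every family is closed.

A subgroup is **primitive** if it preserves no subfield of $\mathbf C(X)$ whose transcendence degree over $\mathbf C$ lies strictly between $0$ and $n$. A **pencil of shears** is a group of maps
$$(b,z)\mapsto\big(b,\;z+P(\varphi(b))\big),\qquad P\in\mathbf C[T],$$
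where $X$ is identified birationally with $B\times\mathbb A^1$ and $\varphi\in\mathbf C(B)$ is non-constant.

**Theorem C.** *Let $n\ge3$. Let $N\subset\mathrm{Bir}(X)$ be an irreducible subgroup whose closure is primitive and contains a pencil of shears. There is a finite set $F\subset N$ with the following property. For every irreducible family $W$ containing $F$, there are $q\ge1$ and a dense open set $U\subset W^q$ such that $g_q\cdots g_1$ is generalized loxodromic in $\mathrm{Bir}(X)$ for all $(g_i)\in U$.*

### 1.5. Description of the paper

Section 2 gives a metric criterion for an element to be generalized loxodromic. Section 3 studies *heights*, that is, curve classes on all models of $X$ at once. The canonical degree of a height controls its field of definition, and we deduce that bigness of $w+s_*w'$ is a Zariski open condition on $s$. Section 4 checks this condition using shears.

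Section 5 contains the main step. A height that comes from far back along a generic word depends only on the early letters, and one that comes from far ahead depends only on the late letters. The middle letter is generic with respect to both, so their sum is big. This forbids cancellation of degrees. Sections 6 and 7 contain the applications and some comments.

# Part A. Metric geometry and normal subgroups

## 2. Constricting axes

### 2.1. Definition and first properties

Let $\Gamma$ be a group with a left-invariant metric $d$, which need not be geodesic. A **constricting axis** for $g\in\Gamma$ is an unbounded sequence $A=(x_i)_{i\in\mathbf Z}$ in $\Gamma$, with $gx_i=x_{i+q}$ for some $q\geq1$, together with a map $\pi\colon\Gamma\to\mathbf Z$ and a constant $C$ such that $|\pi(x_i)-i|\le C$ and
$$d(y,x_i)+d(x_i,z)\le d(y,z)+C\quad\text{whenever }\ \pi(y)+C\le i\le\pi(z)-C.\tag{2.1}$$
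This is a variant of the contraction property of [Sis]. In this section, $O(1)$ denotes a quantity bounded in terms of these data.

**Lemma 2.1.** *There is $\ell>0$ such that:*

1. $d(x_i,x_j)=\ell|i-j|+O(1)$;
2. $d(y,x_j)=d(y,x_{\pi(y)})+\ell|\pi(y)-j|+O(1)$;
3. $d(y,z)=d(y,x_{\pi(y)})+\ell|\pi(y)-\pi(z)|+d(x_{\pi(z)},z)+O(1)$ *if* $|\pi(y)-\pi(z)|\ge2C+1$.

*Proof.* By periodicity, $d(x_i,x_{i+1})$ is bounded. By (2.1), distances along $A$ are additive up to $O(1)$. Together with periodicity and unboundedness, this gives (1). For (2), apply (2.1) to $y$ and $x_j$, with $i$ at bounded distance from $\pi(y)$. When $j$ is itself close to $\pi(y)$, the triangle inequality suffices. For (3), apply (2.1) in the same way and then use (2) for $z$. ∎

**Lemma 2.2.** *There is a constant $\rho_0$ with the following property. Let $\gamma\in\Gamma$, and let $I$ be a sufficiently long interval with both endpoints in $\pi(\gamma A)$. Then there are $\epsilon=\pm1$ and $e\in\mathbf Z$ such that $d(\gamma x_{\epsilon i+e},x_i)\le\rho_0$ for all $i\in I$.*

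*Proof.* Let $y,z\in\gamma A$ project to the endpoints of $I$. For $i\in I$, Lemma 2.1 gives $d(y,x_i)+d(x_i,z)\le d(y,z)+O(1)$. Put $p(i)=\pi(\gamma^{-1}x_i)$. By Lemma 2.1(2), applied to $\gamma^{-1}x_i$, the left side is at least $d(y,z)+2d(x_i,\gamma x_{p(i)})-O(1)$. So $d(x_i,\gamma x_{p(i)})=O(1)$. Now Lemma 2.1(1) gives $|p(i)-p(i')|=|i-i'|+O(1)$, whence $p(i)=\epsilon i+e+O(1)$. ∎

Let $E$ be the group of elements $\gamma$ such that $\gamma A$ is at finite Hausdorff distance from $A$. Set
$$B_{\rho,R}=\{b\in\Gamma: d(bx_i,x_i)\le\rho\text{ for }|i|\le R\},\qquad B_\rho=\bigcap_RB_{\rho,R}.$$
For $\gamma\in E$, Lemma 2.2 applies to an exhaustion of $\mathbf Z$, so its conclusion holds for all $i$. The elements with $\epsilon=1$ form a subgroup $E^+$ of index at most $2$, and for some constant $\rho_1$,
$$E^+=\bigcup_{j\in\mathbf Z}g^jB_{\rho_1}.\tag{2.2}$$
By Lemma 2.1(1), a bounded subset of $E^+$ meets only finitely many of the sets $g^jB_{\rho_1}$.

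### 2.2. The criterion

We recall Theorems A and B of [BBF]. Let $\mathcal Y$ be a collection of copies of a quasi-line, permuted isometrically by $\Gamma$, with equivariant subsets $\mathrm{pr}_Y(Y')\subset Y$ for $Y\ne Y'$. Put $d_Y(Y',Y'')=\mathrm{diam}(\mathrm{pr}_YY'\cup\mathrm{pr}_YY'')$. Suppose that for some $\theta$:

- (P0) $\mathrm{diam}\,\mathrm{pr}_Y(Y')\le\theta$;
- (P1) $d_Y(Y',Y'')>\theta$ implies $d_{Y'}(Y,Y'')\le\theta$;
- (P2) for fixed $Y',Y''$, only finitely many $Y$ satisfy $d_Y(Y',Y'')>\theta$.

Then $\Gamma$ acts on a quasi-tree in which the spaces $Y$ embed isometrically and equivariantly, and the nearest point projection of $Y'$ to $Y$ has uniformly bounded diameter.

**Theorem 2.3.** *Suppose that $g$ has a constricting axis, and that for every $\rho$ some $B_{\rho,R}$ is finite. Then $g$ is generalized loxodromic.*

*Proof.* We follow the scheme of [BBF, Theorem H], which is stated for geodesic spaces. By (2.2), $\langle g\rangle$ has finite index in $E$. Let $\mathcal Y$ be the set of cosets $\gamma E$, viewed as copies of a Cayley graph of $E$. On each of them $d$ is quasi-isometric to the word metric, so we may check the axioms with $d$.

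Let $p_Y(z)$ denote any point of $Y$ nearest to $z$, and let $\mathrm{pr}_Y(Y')$ be the set of all $p_Y(z)$ with $z\in Y'$. By Lemma 2.1,
$$d(z,y)=d(z,p_Yz)+d(p_Yz,y)+O(1)\qquad(y\in Y),\tag{2.3}$$
and, when $p_Yz$ and $p_Yz'$ are far apart,
$$d(z,z')=d(z,p_Yz)+d(p_Yz,p_Yz')+d(p_Yz',z')+O(1).\tag{2.4}$$

*(P0).* Choose $R$ with $B_{2\rho_0,R}=B_{2\rho_0}$. Suppose that $\pi(\gamma A)$ has very large diameter. By Lemma 2.2, the element $b=\gamma g^\epsilon\gamma^{-1}g^{-1}$ moves a long run of consecutive points $x_i$ by at most $2\rho_0$. Conjugating by a power of $g$, we find that $b\in B_{2\rho_0}$. So $\gamma g\gamma^{-1}$ is an element of infinite order in $E$. Hence $\gamma$ commensurates $\langle g\rangle$, and $\gamma\in E$.

*(P1).* Suppose that $d_Y(Y',Y'')$ is large, and fix $p\in\mathrm{pr}_Y(Y')$. For $z\in Y''$ and $y\in Y'$, (2.4) gives $d(z,y)=d(z,p)+d(p,y)+O(1)$. So a point of $Y'$ nearest to $z$ realizes $d(p,Y')$ up to $O(1)$. By (2.3), it lies within $O(1)$ of $\mathrm{pr}_{Y'}(Y)$.

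*(P2).* Fix $z\in Y'$ and $z'\in Y''$. If $d_Y(Y',Y'')$ is large, then $d(z,Y)\le d(z,z')+O(1)$. So it suffices to show that two such cosets $Y_1\ne Y_2$ satisfy $|d(z,Y_1)-d(z,Y_2)|\ge1$. By (2.4), if $p_{Y_1}(z)$ is far from $\mathrm{pr}_{Y_1}(Y_2)$, then $d(z,Y_2)\ge d(z,Y_1)+1$. The same holds with the indices exchanged, and with $z'$ in place of $z$. If neither case occurs for $z$, then both occur for $z'$, which is absurd.

In the resulting quasi-tree, $g$ translates along $E$. An element $\gamma$ that almost fixes two distant points of $E$ gives $\gamma E$ a large projection on $E$, so it belongs to $E$. Since $E$ acts properly on its Cayley graph, $g$ is WPD. ∎

# Part B. Algebraic geometry and the Cremona group

Fix a very ample divisor $H$ on $X$, and put $\deg g=g^*H\cdot H^{n-1}$. We use the following standard facts [BF, RUS].

- Products and inverses of families are families. Hence the closure of a subgroup is a subgroup, and a product of irreducible subsets is irreducible.
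- The degree is bounded on each family and is lower semicontinuous. Subsets of bounded degree are Noetherian.
- A closed irreducible subgroup of bounded degree is an algebraic group, and it acts regularly on some smooth projective model of $X$.

## 3. Heights

In this section $X$ is rationally connected, so $\mathrm{Pic}(X)$ is finitely generated and unchanged by field extension. All fields $k,k_1,\dots$ are algebraically closed extensions of $\mathbf C$. The letter $c$ denotes constants depending only on $(X,H)$.

### 3.1. Linear systems and heights

A **model** over $k$ is a smooth projective $k$-variety with a birational map to $X_k$. A **linear system** is a non-zero finite-dimensional $k$-subspace $V\subset k(X)$. On a suitable model it defines a base point free class $M_V$, which does not change when $V$ is multiplied by a function. We have $M_{VV'}=M_V+M_{V'}$, and $M_{V'}-M_V$ is effective if $V\subset V'$. Put $\deg V=M_V\cdot H^{n-1}$.

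We view each $H^0(X,L)$ as a space of complex rational functions, and write $V_0=H^0(X,H)$. Up to a factor, every $V$ is a subspace of some $H^0(X,L)\otimes k$ without fixed component. If $\deg V$ is bounded, $L$ lies in a finite set. Moreover,
$$\dim V\le c(1+\deg V)^n.\tag{3.1}$$

A **height** over $k$ is a collection of homomorphisms $w\colon\mathrm{Pic}(Y)\to\mathbf R$, one for each model $Y$, that are compatible with pull-back and non-negative on effective classes. These are the globally valued field structures on $k(X)$ of [BDHS]; compare the spaces of b-classes in [DF]. A height is non-negative on big classes, so it factors through numerical equivalence. We write
$$w(V)=w(M_V),\qquad w(\varphi)=w(\langle1,\varphi\rangle),\qquad h(w)=w(H).$$
Birational maps act by $g_*w(V)=w(g^*V)$. The basic example is $w_0(D)=D\cdot H^{n-1}$, for which $h(g_*w_0)=\deg g$. Siu's inequality [Laz, Theorem 2.2.15] gives
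$$w(V)\le n\,h(w)\deg V,\qquad\text{and so}\qquad\deg(gg')\le n\deg g\,\deg g'.\tag{3.2}$$
In particular $h(w)>0$ when $w\ne0$.

The **canonical degree** of $w$ is $\kappa(w)=\sup_Yw(K_Y)$. The number $w(K_Y)$ can only increase under blow-up. The quantity $\kappa$ is invariant under birational maps, and $\kappa(w)\ge w(K_X)\geq-c\,h(w)$. Put $\kappa_0=\max(0,K_X\cdot H^{n-1})$. We call $w$ **admissible** if
$$\kappa(w)\le\kappa_0\,h(g_*w)\quad\text{for all }g\in\mathrm{Bir}(X_k).$$
The height $w_0$ is admissible. Admissibility is preserved by sums, positive scalars, birational maps and restriction to subfields.

### 3.2. Limits

Let $(k_i)$ be a family of fields, fix an ultrafilter, and let $k$ be the ultraproduct. A model, divisor, linear system or birational map over $k$ is defined over a finitely generated $\mathbf C$-algebra. It is therefore a limit of objects of the same kind over the $k_i$, and almost all of these inherit its degree, smoothness and effectivity. Conversely, points of a fixed variety have limits, and so do linear systems of bounded degree.

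Let $w_i$ be heights over $k_i$ with $h(w_i)$ bounded. Then $w(D)=\lim w_i(D_i)$ defines a height over $k$. The limit is finite because $aH\pm D$ is big for large $a$. We have $\kappa(w)\le\lim\kappa(w_i)$ and $g_*w=\lim g_{i*}w_i$ for $g=\lim g_i$. Hence limits of admissible heights are admissible.

### 3.3. Big heights

Put $\beta(w)=\inf\{w(V)/\deg V:\deg V>0\}$, and call $w$ **big** if $\beta(w)>0$. By (3.2), bigness is invariant under birational maps. The bigness of $aw+a'w'$ does not depend on the positive numbers $a,a'$.

**Lemma 3.1.** *Suppose that there is $C$ such that $M_V^n\le C\,w(V)^n$ for every $V$ defining a birational map onto its image. Then $w$ is big.*

*Proof.* Apply the hypothesis to $V^aV_0^b$ and use homogeneity. For every real $b>0$ we obtain
$$nb^{n-1}\deg V\le(M_V+bH)^n\le C\big(w(V)+b\,h(w)\big)^n.$$
Let $b$ tend to $w(V)$. ∎

The next lemma is a form of Demailly's approximation by multiplier ideals.

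**Lemma 3.2.** *Let $\deg V>0$, and let $S\ge1$ be an integer. There is a linear system $V'$ with $|\deg V'-S|\le c$ such that every admissible height satisfies*
$$w(V')\le S\,\frac{w(V)}{\deg V}+c\,h(w).$$

*Proof.* View $V$ as a subsystem of $|L|$ without fixed component, and put $\lambda=S/\deg V$. Let $\mu\colon Y\to X$ be a log resolution, with $\mu^*L=M_V+\Phi$. The divisor $\Phi$ is exceptional. Let $\mathcal J=\mu_*\mathcal O(K_{Y/X}-\lfloor\lambda\Phi\rfloor)$ be the multiplier ideal; it is trivial in codimension one.

Choose an integral divisor $L'$ such that $L'-\lambda L$ lies in a fixed bounded subset of the ample cone. By Nadel vanishing and Castelnuovo–Mumford regularity [Laz, §9.4], the sheaf $\mathcal O(K_X+L'+nH)\otimes\mathcal J$ is globally generated. Let $V'$ be its space of sections. Its degree is $S+O(1)$.

We may assume that $\mathcal J\cdot\mathcal O_Y=\mathcal O(-\Phi')$. Then $\Phi'\ge\lfloor\lambda\Phi\rfloor-K_{Y/X}\ge\lambda\Phi-2K_{Y/X}$. Hence
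$$w(V')\le\lambda w(V)+c\,h(w)+2w(K_{Y/X}),$$
and the last term is at most $c\,h(w)$ by admissibility. ∎

**Corollary 3.3.** *If $w$ is a limit of admissible heights $w_i$, then $\beta(w)\le\lim\beta(w_i)$.*

*Proof.* Apply Lemma 3.2 to systems that almost realize $\beta(w_i)$. The resulting systems have bounded degree, so they have a limit. It shows that $(S-c)\beta(w)\le S\lim\beta(w_i)+c\,h(w)$. Let $S$ tend to infinity. ∎

### 3.4. Fields of definition

For $k_1\subset k$, write $\kappa(w|k_1)$ for the canonical degree of the restriction of $w$ to models over $k_1$. It increases with $k_1$, and it is invariant under birational maps defined over $k_1$. We say that an admissible height $w$ is **defined over** $k_1$ if $\kappa(w|k_1)=\kappa(w)$. The next lemma justifies the name.

**Lemma 3.4.** *Let $k_1\subset k_2\subset k$, and let $w$ be admissible over $k$. Let $V\subset H^0(X,L)\otimes k_2$ have no fixed component. Let $\widehat V$ be the smallest subspace defined over $k_1$ that contains $V$, and put $m=\dim\widehat V$. Then*
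$$w(\widehat V)\le w(V)+2m\big(\kappa(w|k_2)-\kappa(w|k_1)\big).$$

*Proof.* Let $\varepsilon>0$. Choose a $k_1$-model $Y\to X$ on which $\widehat V$ is base point free and $w(K_Y)\ge\kappa(w|k_1)-\varepsilon$. Let $\mathfrak b$ be the base ideal of the subsystem $V\subset\widehat V$ on $Y$.

The zero set of $\mathfrak b$ contains no subvariety defined over $k_1$. Indeed, the sections vanishing on such a subvariety would form a proper $k_1$-subspace of $\widehat V$ containing $V$. In particular the zero set contains no divisor exceptional over $X$. Since $V$ has no fixed component on $X$, the zero set has codimension at least $2$.

Let $y\in Y(k_2)$, and let $T$ be the smallest $k_1$-subvariety containing $y$. Some section in $V$ is not identically zero on $T$. In characteristic zero, the rank of the evaluation of $\widehat V|_T$ on $j$-jets at a generic point increases strictly with $j$ until it reaches $\dim\widehat V|_T$. The point $y$ is generic in $T$ over $k_1$, so that section vanishes to order less than $m$ at $y$ along $T$. Therefore $\mathrm{ord}_y\,\mathfrak b<m$ for every $y$.

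It follows that the multiplier ideal of $\mathfrak b^{1/m}$ is trivial [Laz, Proposition 9.5.13]. Take a log resolution $Y'\to Y$ over $k_2$, with $\mathfrak b\cdot\mathcal O_{Y'}=\mathcal O(-\Phi)$. Then $\Phi$ is exceptional and $\lfloor\Phi/m\rfloor\le K_{Y'/Y}$, so $\Phi\le2mK_{Y'/Y}$. Thus
$$w(\widehat V)-w(V)=w(\Phi)\le2m\big(\kappa(w|k_2)-\kappa(w|k_1)+\varepsilon\big).\qquad∎$$

### 3.5. Specialization

Let $W$ be an irreducible complex family. Let $t\in W(k)$ be generic over $k_1$, and let $s\in W(\mathbf C)$. Choose a valuation ring of $k$ containing $k_1$, with residue field $k_1$, along which $t$ specializes to $s$. Its Gauss extension to $k(X)$ has the same value group and has residue field $k_1(X)$. By the definition of a family, $t^*$ preserves this valuation and induces $s^*$ on the residue field.

Every linear system $V$ over $k$ thus has a reduction $\overline V$ over $k_1$, and
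$$\dim\overline V=\dim V,\qquad\overline{t^*V}=s^*\overline V,\qquad w(\overline V)\le w(\widehat V)\tag{3.3}$$
for every height $w$. Here $\widehat V$ is formed after removing the fixed components of $V$. The inequality holds because, up to a factor, $\overline V$ is contained in $\widehat V$.

**Proposition 3.5.** *Let $w,w'$ be admissible heights over $k$ that are defined over $k_1$. Let $t\in W(k)$ be generic over $k_1$. If the restriction of $w+s_*w'$ to $k_1$ is big for some $s\in W(\mathbf C)$, then $w+t_*w'$ is big.*

*Proof.* Put $u=w+t_*w'$. By Lemma 3.4 and (3.3), applied to $V$ and to $t^*V$,
$$(w+s_*w')(\overline V)\le u(V).$$
So $\deg\overline V\le Cu(V)$, with $C$ independent of $V$. By (3.1),
$$\dim V=\dim\overline V\le c\big(1+Cu(V)\big)^n.$$
If $V$ defines a birational map, then $\dim V^j\sim j^nM_V^n/n!$. Applying the inequality to $V^j$ gives $M_V^n\le C'u(V)^n$. Lemma 3.1 concludes. ∎

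**Proposition 3.6.** *For admissible heights $w,w'$ over $k$, the set*
$$\Sigma=\{s\in\mathrm{Bir}(X): w+s_*w'\text{ is not big}\}$$
*is Zariski closed.*

*Proof.* Let $W$ be an irreducible family in which $\Sigma$ is dense. We must show that $W\subset\Sigma$. Choose an ultrafilter on the preimage of $\Sigma$ in $W$ that contains the trace of every dense open set. Let $k^*$ be the corresponding ultrapower of $k$. The limit $t\in W(k^*)$ of the tautological family of points is generic over $k$.

Let $w^*,w'^*$ be the limits of the constant families $w,w'$. They extend $w,w'$ and have no larger canonical degree, so they are defined over $k$. By Corollary 3.3, $w^*+t_*w'^*$ is not big. By Proposition 3.5, no $w+s_*w'$ with $s\in W(\mathbf C)$ is big. ∎

## 4. Shears and big pairs

Let $N$ be as in Theorem C, with closure $\overline N$. Until §5.4 we only assume $n\ge2$. Let $\partial=\partial/\partial z$ and $\varphi$ be the vector field and the function of the given pencil of shears.

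Each conjugate $\xi$ of $\partial$ under $\overline N$ comes with a fibration by rational curves and a pencil of shears in $\overline N$. We write $w_\xi$ for the height given by intersection with a general fibre. By primitivity, the functions $\varphi\circ\gamma$ with $\gamma\in\overline N$ generate a field of transcendence degree $n$.

### 4.1. A connecting pair

**Lemma 4.1.** *There are two conjugates $\xi,\zeta$ of $\partial$ such that two general points of $X$ are joined by a chain of $n$ general fibres of $\xi$ or $\zeta$. In particular, $X$ is rationally connected.*

*Proof.* Choose conjugates $\xi,\zeta$ for which the distribution $\mathcal D$ spanned by their iterated brackets has maximal generic rank $r$. Start at a general point and follow the flows of $\xi$ and $\zeta$ successively. The subvarieties swept out are tangent to $\mathcal D$. As long as such a subvariety has dimension less than $r$, one of the two fields is not tangent to it, and following that field increases the dimension. So $r$ steps sweep out an algebraic leaf of $\mathcal D$. It remains to show that $r=n$.

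Suppose that $r<n$. Having algebraic leaves, $\mathcal D$ has a non-constant rational first integral. Consider the three closed conditions on $\gamma\in\overline N$:
$$\gamma^*\partial\in\mathcal D,\qquad\xi(\varphi\circ\gamma)=0,\qquad\zeta(\varphi\circ\gamma)=0.$$
The first does not hold identically, because the common first integrals of all conjugates of $\partial$ form an invariant field, which would contradict primitivity. Neither do the other two, since the $\varphi\circ\gamma$ generate a field of transcendence degree $n$. As $\overline N$ is irreducible, we may replace $(\partial,\varphi)$ by a conjugate and assume that $\partial\notin\mathcal D$, $\xi(\varphi)\neq0$ and $\zeta(\varphi)\ne0$.

Take a general point $x$, with maximal ideal $\mathfrak m$, and subtract a constant so that $\varphi(x)=0$. Choose $j$ such that the brackets of length at most $j$ span $\mathcal D_x$. The shear $\tau=\exp(\varphi^{j+1}\partial)$ lies in $\overline N$, and
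$$\tau_*\zeta\equiv\zeta+(j+1)\varphi^j\zeta(\varphi)\,\partial\pmod{\mathfrak m^{j+1}}.$$
Replacing $\zeta$ by $\tau_*\zeta$ does not change the values at $x$ of the brackets of length at most $j$. It changes the value of $(\mathrm{ad}\,\xi)^j\zeta$ by $(j+1)!\,\xi(\varphi)^j\zeta(\varphi)\,\partial$, which is not in $\mathcal D_x$. This contradicts the maximality of $r$. ∎

**Lemma 4.2.** *Over every field $k$, the height $w_\xi+w_\zeta$ is big.*

*Proof.* Let $V$ define a birational map. Work on a model on which $V$ and both fibrations are regular. General fibres are free rational curves, so a chain of them can be smoothed while keeping one point fixed [Kol, II.7.6]. Hence a general point $x$ is joined to a general second point by an irreducible curve of $M_V$-degree at most $\delta=n(w_\xi+w_\zeta)(V)$. For a nef and big divisor, this implies $M_V^n\le\delta^n$ [Kol, V.2.9]. Apply Lemma 3.1. ∎

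### 4.2. Moving heights into general position

**Lemma 4.3.** *Let $w\neq0$ be an admissible height. There is a sequence $\gamma_j\in\overline N$ such that the heights $\gamma_{j*}w/h(\gamma_{j*}w)$ have a positive multiple of $w_\xi$ as a limit. The same holds for $\zeta$.*

*Proof.* Write the pencil of shears of $\xi$ in coordinates $(b,z)$, with function $\varphi$. Choose $n$ algebraically independent translates of $\varphi$. The product of the pencils they define is a big class, so $w$ is positive on one of them. After translating $w$, we may assume that $w(\varphi)>0$.

Let $\tau_j(b,z)=(b,z+\varphi^j)$. Since $\langle1,\varphi^j\rangle\subset\langle1,z+\varphi^j\rangle\langle1,z\rangle$, we have
$$\tau_{j*}w(z)=w(z+\varphi^j)\ge j\,w(\varphi)-w(z).$$
So $h(\tau_{j*}w)$ tends to infinity by (3.2). On the other hand, $\tau_{j*}w$ is constant on classes pulled back from the base. The normalized limit $u$, along a non-principal ultrafilter, therefore vanishes on the pull-back of an ample class of the base, and hence on every vertical divisor.

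On a model where the fibration and $z$ are regular, every divisor $D$ is linearly equivalent to $w_\xi(D)\cdot z^*(0)$ plus a vertical divisor. Thus $u=u(z)\,w_\xi$, and $u\ne0$ because $h(u)=1$. ∎

**Proposition 4.4.** *There is a finite set $F\subset N$, containing the identity, with the following property. For every field $k$ and all non-zero admissible heights $w,w'$ over $k$:*

1. *$w+s_*w'$ is big for some $s\in F$;*
2. *$h(s_*w)\ge3h(w)$ for some $s\in F$.*

*Proof.* By Lemmas 4.2 and 4.3 and Corollary 3.3, there are $\gamma,\gamma'\in\overline N$ such that $\gamma_*w+\gamma'_*w'$ is big. So the closed set $\Sigma$ of Proposition 3.6 does not contain $\gamma^{-1}\gamma'$, and hence does not contain $N$.

We claim that there are a finite set $F_0\subset N$ and $\eta_0>0$ such that, whenever $h(w)=h(w')=1$, some $s\in F_0$ satisfies $\beta(w+s_*w')\ge\eta_0$. Otherwise, choose a counterexample for each pair $(F_0,\eta_0)$, and take a limit as $F_0$ exhausts $N$ and $\eta_0$ tends to $0$. By Corollary 3.3, the limit pair has $N\subset\Sigma$, a contradiction.

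The degree is unbounded on a pencil of shears, so by semicontinuity it is unbounded on $N$. Choose $f\in N$ with $\eta_0\deg f\ge6$. Apply the claim with $w'=w$, and evaluate on $f^*V_0$. This gives $h(f_*w)+h((fs)_*w)\ge6h(w)$ for some $s\in F_0$. Take $F=\{\mathrm{id},f\}\cup F_0\cup fF_0$. ∎

## 5. Generic words

Fix an irreducible family $W$ containing $F$. Given letters $g_i$ of $W$ and a height $w$, we put $w_{(0)}=w$ and define $w_{(i)}$ in both directions by $w_{(i)}=g_{i*}w_{(i-1)}$. We write $h_i(w)=h(w_{(i)})$.

### 5.1. Growth

**Proposition 5.1.** *After replacing $W$ by a power $W^r$, there is a dense open set $U_1\subset W^2$ such that*
$$h_{-1}(w)+h_1(w)\ge4h_0(w)$$
*for all $(g_0,g_1)\in U_1$ and all admissible heights $w$ over $\mathbf C$.*

*Proof.* We first work with generic letters. Let $k_1\subset k_2\subset k$, let $t\in W(k_2)$ be generic over $k_1$, and let $w$ be admissible over $k$. By (3.3), the system $V=t^*V_0$ satisfies $w(s^*V_0)\le w(\widehat V)$ for every $s\in F$. The dimension of $\widehat V$ is bounded in terms of $W$. By Lemma 3.4 and Proposition 4.4(2), there is a constant $C_0=C_0(W)$ such that
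$$h(t_*w)\ge3h(w)-C_0\big(\kappa(w|k_2)-\kappa(w|k_1)\big).\tag{5.1}$$

Now let $(t_{-r+1},\dots,t_r)\in W^{2r}(k)$ be generic over $\mathbf C$, and use these points as letters. Let $k_j$ be the algebraic closure of $\mathbf C(t_i:i\le j)$, and put $\chi_j=\kappa(w_{(j)}|k_j)$. Since $t_{j+1}$ is defined over $k_{j+1}$, inequality (5.1) reads
$$3h_j-h_{j+1}\le C_0(\chi_{j+1}-\chi_j).$$
For $1\le a\le r$, we have $\chi_a\le\kappa(w)\le\kappa_0h_{-a}$ and $\chi_{-a}\ge-c\,h_{-a}$. Summing over $-a\le j<a$ gives
$$\sum_{|j|<a}h_j\le C_1(h_{-a}+h_a),$$
with $C_1$ independent of $a$ and $r$. So the sums on the left grow by a factor of at least $1+1/C_1$ at each step, and
$$h_{-r}+h_r\ge C_1^{-1}(1+1/C_1)^{r-1}h_0.$$
Choose $r$ so that the right side is at least $5h_0$, and replace $W$ by $W^r$. The new family still contains $F$.

Suppose that the pairs $(g_0,g_1)$ admitting a counterexample $w$ are dense in $W^2$. Normalize by $h(w)=1$, and take a limit along an ultrafilter containing the traces of all dense open sets. We obtain a generic pair of letters and an admissible height with $h_0=1$ and $h_{-1}+h_1\le4$. This is a contradiction. ∎

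### 5.2. Heights from the two ends

**Proposition 5.2.** *There are $m\ge1$, $\eta>0$ and a dense open set $U_2\subset W^{2m}$ with the following property. Let $(g_{-m+1},\dots,g_m)\in U_2$, and let $w,w'$ be admissible heights over $\mathbf C$ with $h(w)=h(w')=1$. If*
$$h_{-j}(w)\le2^{-j}\quad\text{and}\quad h_j(w')\le2^{-j}\qquad(1\le j\le m),\tag{5.2}$$
*then $\beta(w+w')\ge\eta$.*

*Proof.* Suppose not. Then, for each $m$, the tuples that admit a counterexample with $\eta=1/m$ are dense in $W^{2m}$. On the disjoint union of these sets of tuples, consider the conditions "$m\ge a$ and $(g_{-a+1},\dots,g_a)\in U$", where $a\geq1$ and $U\subset W^{2a}$ is dense and open. They have the finite intersection property. Take a limit along an ultrafilter containing all of them.

We obtain independent generic letters $(t_i)_{i\in\mathbf Z}$ and admissible heights $w,w'$ that satisfy (5.2) for all $j$. By Corollary 3.3, $w+w'$ is not big.

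Let $k_1$ be the algebraic closure of $\mathbf C(t_i:i\ne1)$. The map carrying $w$ to $w_{(-j)}$ is defined over $k_1$, so
$$-c\,2^{-j}\le\kappa(w_{(-j)}|k_1)=\kappa(w|k_1)\le\kappa(w)\le\kappa_02^{-j}.$$
Letting $j$ tend to infinity, we see that $w$ is defined over $k_1$. The same argument with the letters $t_2,t_3,\dots$ shows that $w'_{(1)}$ is defined over $k_1$.

By Proposition 4.4(1), the restriction of $w'_{(1)}+s_*w$ to $k_1$ is big for some $s\in F$. The letter $t_1$ is generic over $k_1$. So Proposition 3.5 shows that $w'_{(1)}+t_{1*}w=t_{1*}(w+w')$ is big, a contradiction. ∎

### 5.3. The axis

Take $q=2m$. Let $U\subset W^q$ be the dense open set of tuples whose periodic extension $(g_i)_{i\in\mathbf Z}$ has every window of length $2$ in $U_1$ and every window of length $2m$ in $U_2$. Fix such a tuple. Put $a_0=\mathrm{id}$, $a_i=g_ia_{i-1}$ and $g=a_q$. Then $a_{i+q}=a_ig$ and $w_{(i)}=a_{i*}w$.

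Let $w\ne0$ be an admissible height over $\mathbf C$ with integer values. Let $\pi(w)$ be the smallest index at which $h_i(w)$ is minimal. This makes sense, because Proposition 5.1 shows that, starting from any minimizing index $p$,
$$h_{i+1}\ge3h_i\quad(i>p),\qquad h_{i-1}\ge3h_i\quad(i<p).\tag{5.3}$$
Proposition 5.2 now gives
$$\beta\left(\frac{w_{(i)}}{h_i(w)}+\frac{w'_{(i)}}{h_i(w')}\right)\ge\eta\qquad\text{if }\ \pi(w)+m<i<\pi(w')-m.\tag{5.4}$$

By (3.2), the formula
$$d(y,z)=\log\big(n\deg(y^{-1}z)\big)+\log\big(n\deg(z^{-1}y)\big)\qquad(y\ne z)$$
defines a left-invariant metric on $\mathrm{Bir}(X)$. Put $x_i=a_i^{-1}$ and $\pi(y)=\pi(y_*w_0)$. Note that $h_i(y_*w_0)=\deg(x_i^{-1}y)$.

**Proposition 5.3.** *The sequence $(x_i)$ is a constricting axis for $g^{-1}$.*

*Proof.* We have $g^{-1}x_i=x_{i+q}$. The difference $\pi(x_i)-i$ is periodic, hence bounded. The sequence is unbounded by (5.3).

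Suppose that $\pi(y)+C\le i\le\pi(z)-C$, with $C$ large. Evaluate (5.4), for the heights $y_*w_0$ and $z_*w_0$, on the linear system $(z^{-1}x_i)^*V_0$. This gives
$$\frac{\deg(z^{-1}y)}{\deg(x_i^{-1}y)}+\frac{H^n}{\deg(x_i^{-1}z)}\ge\eta\deg(z^{-1}x_i).$$
By (5.3), the second term is at most $\eta/2$ when $C$ is large. Therefore
$$\deg(z^{-1}y)\ge\tfrac\eta2\deg(z^{-1}x_i)\deg(x_i^{-1}y).$$
Evaluating on $(y^{-1}x_i)^*V_0$ gives the same inequality with $y$ and $z$ exchanged. The product of the two inequalities is (2.1). ∎

### 5.4. Proof of Theorem C

Assume now that $n\ge3$. We check the finiteness hypothesis of Theorem 2.3. The sets $B_{\rho,R}$ are closed and of bounded degree, so they equal $B_\rho$ for large $R$. Suppose that some $B_\rho$ is infinite.

Let $\Lambda$ be the union of all irreducible subsets of $E^+$ that have bounded degree and contain the identity. This is an irreducible subgroup normalized by $g$. It is non-trivial, since it contains a translate of an infinite irreducible component of $B_\rho$.

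By (2.2), each of those irreducible subsets lies in finitely many of the closed sets $g^jB_{\rho_1}$, and hence in one of them. That one contains the identity, which bounds $j$. So $\Lambda$ lies in a single set $B_{\rho_2}$. Its closure is then one of the subsets under consideration, so $\Lambda$ is closed. Thus $\Lambda$ is a connected algebraic group of positive dimension. Since $X$ is rationally connected, $\Lambda$ is linear and acts linearly on a projectively embedded model.

For a connected one-dimensional subgroup $T\subset\Lambda$, let $w_T$ be the height defined by a general orbit closure. It has integer values and canonical degree $-2$, so it is admissible. Moreover, $g_*w_T=w_{gTg^{-1}}$.

Suppose first that $\Lambda$ contains an additive group $T$. The orbits of all additive subgroups of $\Lambda$ have bounded degree, because they are parametrized by exponentials of nilpotent matrices of a fixed size. So $h_{jq}(w_T)=h(w_{g^jTg^{-j}})$ is bounded. This contradicts (5.3).

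Otherwise $\Lambda$ is a torus. Let $T$ be a one-dimensional subtorus. Since $\pi(g^j_*w_T)=\pi(w_T)-jq$, inequality (5.4) shows that $g^j_*w_T+g^{-j}_*w_T$ is big for large $j$. But $g^jTg^{-j}$ and $g^{-j}Tg^j$ generate a torus of dimension at most $2<n$. This torus has a non-constant invariant function, on which both heights vanish. This is again a contradiction.

So Theorem 2.3 applies, and $g$ is generalized loxodromic. ∎

## 6. Applications

### 6.1. From families to subgroups

For a subgroup $G\subset\mathrm{Bir}(X)$, let $G^\circ$ be the union of all irreducible families $W$ that contain the identity and in which the parameters of elements of $G$ are dense. Products and inverses of such families are again of this kind. So $G^\circ$ is an irreducible subgroup of $\overline G$, normalized by $G$, and each finite subset of $G^\circ$ lies in one such family.

**Corollary 6.1.** *Let $n\ge3$. If $\overline{G^\circ}$ is primitive and contains a pencil of shears, then every subgroup of $\mathrm{Bir}(X)$ containing $G$ is acylindrically hyperbolic.*

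*Proof.* Apply Theorem C to $N=G^\circ$, choosing $W\supset F$ in which $G$ is dense. Then $U$ contains a tuple of elements of $G$, so $G$ contains a generalized loxodromic element $g$. By (5.3) and (3.2), a virtually cyclic group containing $g$ has only finitely many elements of each degree. But $G$ is dense in the non-constant family $W$. So no group containing $G$ is virtually cyclic. ∎

### 6.2. The Cremona group

Write $\mathrm{PGL}=\mathrm{PGL}_{n+1}(\mathbf C)$, with $n\ge3$. This group is primitive, because it preserves no proper non-zero distribution. The next two lemmas use the rescaling argument of Blanc and Zimmermann [BZ].

**Lemma 6.2.** *A closed subgroup $M$ that strictly contains $\mathrm{PGL}$ contains all the shears $(x_1+P(x_2),x_2,\dots,x_n)$.*

*Proof.* Let $f\in M$ be non-linear. The image of a general line is not a line, so its general point is not an inflection point. Composing with linear maps, we may assume that $f$ fixes the origin, is tangent to the identity there, and has a first component in which the coefficient of $x_2^2$ is $1$.

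Put $\delta_\lambda=\mathrm{diag}(\lambda^4,\lambda^2,\lambda^3,\dots,\lambda^3)$. The maps $\delta_\lambda^{-1}f\delta_\lambda$ extend to a family whose member at $\lambda=0$ is $(x_1+x_2^2,x_2,\dots,x_n)$. This map therefore lies in $M$. By Derksen's theorem [vdE, Theorem 5.2.1], for $n\geq 3$ it generates the whole tame group together with the affine group. ∎

**Lemma 6.3.** *A non-trivial closed subgroup $M$ normalized by $\mathrm{PGL}$ contains $\mathrm{PGL}$.*

*Proof.* Let $s\in M\setminus\{\mathrm{id}\}$, and let $p$ be a general point. Let $l$ be a homothety of ratio $2$, centred at $p$, whose hyperplane at infinity contains $s(p)$. The commutator $s^{-1}l^{-1}sl$ lies in $M$ and fixes $p$, and its differential at $p$ has the eigenvalue $2$. This differential is a limit of conjugates of the commutator by homotheties centred at $p$. So $M$ meets the simple group $\mathrm{PGL}$ non-trivially, and therefore contains it. ∎

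*Proof of the Main Theorem.* Suppose that $G^\circ$ is trivial. Then every irreducible family in which $G$ is dense is constant. So $G$ is closed and meets each family in a finite set, contrary to $\overline G\supset\mathrm{PGL}$.

Hence $M=\overline{G^\circ}$ is non-trivial. It is normalized by $\overline G$, so it contains $\mathrm{PGL}$ by Lemma 6.3. By Lemma 6.2, $\overline G$ contains all the shears $x_1\mapsto x_1+P(x_2)$. Their commutators with the translation $x_2\mapsto x_2+1$ lie in $M$. These commutators give the whole pencil, since every polynomial has the form $P(T+1)-P(T)$. Corollary 6.1 applies. ∎

*Proof of Theorem A.* Let $N$ be generated by $\mathrm{PGL}$ and $f\,\mathrm{PGL}\,f^{-1}$. It is irreducible. It is larger than $\mathrm{PGL}$, because a map normalizing this transitive group has no indeterminacy point and is therefore linear. By Lemma 6.2, Theorem C applies to $N$. The finite set $F$ lies in the family $W=(\mathrm{PGL}\cdot f\,\mathrm{PGL}\,f^{-1})^j$ for some $j$, and the products in Theorem C have the stated form. ∎

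### 6.3. Affine varieties

*Proof of Theorem B.* Put $G=\mathrm{SAut}(Z)$ and $K=\mathbf C(Z)^G$. The field $K$ is algebraically closed in $\mathbf C(Z)$. The transcendence degree $r$ of $\mathbf C(Z)$ over $K$ is the dimension of a general orbit [AFKKZ].

We recall two facts about a non-zero locally nilpotent derivation $\partial$ of $\mathbf C[Z]$, with kernel $R$. First, $\mathbf C(Z)=\mathrm{Frac}(R)(z)$ for some $z$ with $\partial z=1$. Second, $\exp(\varphi\partial)\in G$ for all $\varphi\in R$.

If $r=0$, the group $G$ is trivial. If $r=1$, all these derivations have the same kernel, and they are $K$-multiples of one another. Then $G$ is an infinite abelian group, so it is not simple.

Let $r\ge2$. Identify $\overline K$ with $\mathbf C$ as an abstract field, and let $X$ be a smooth projective model of $\overline K\otimes_K\mathbf C(Z)$. It has dimension $r$, and $G$ embeds in $\mathrm{Bir}(X)$. The original field of constants is Zariski dense in $\overline K$. So $G^\circ$ contains $G$, and it contains the pencil of shears $\exp(P(\varphi)\partial)$ for any $\varphi\in R$ transcendental over $K$.

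We check that $G$ is primitive on $X$. Let $K'$ be an invariant subfield containing a non-constant function $u$. Choose a locally nilpotent derivation $\partial$ with $\partial u\ne0$, and let $R$ be its kernel. The space $\mathcal D$ of derivations of $\overline K(X)$ that vanish on $K'$ is $G$-invariant. So, for $v\in\mathcal D$ and $\varphi\in R$,
$$v(\varphi)\,\partial=\varphi[\partial,v]-[\varphi\partial,v]\in\mathcal D.$$
Since $\partial u\neq0$, this forces $v(\varphi)=0$ for all $\varphi\in R$. Thus $v$ is a multiple of $\partial$, and then $v(u)=0$ gives $v=0$. So $K'$ has transcendence degree $r$.

If $r\ge3$, Corollary 6.1 gives all the assertions; in the case of an open orbit, $K=\mathbf C$ and $\mathrm{Bir}(X)=\mathrm{Bir}(Z)$. If $r=2$, the surface $X$ is rational by Lemma 4.1. By (5.3), $G$ contains an element with exponential degree growth. Urech proved that a simple subgroup of $\mathrm{Bir}(\mathbb P^2_{\mathbf C})$ contains no such element [Ure]. ∎

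## 7. Complements

### 7.1. Other groups

Corollary 6.1 requires no knowledge of generators of the ambient group. It applies, for instance, to the group generated by the affine symplectic maps of $\mathbf C^{2m}$, $m\ge2$, and the shears $p_1\mapsto p_1+P(q_1)$. So every group of birational maps containing this one is acylindrically hyperbolic. This includes the groups of polynomial and of birational symplectomorphisms.

### 7.2. The hypotheses

Neither hypothesis of Theorem C can simply be dropped. The simple group $\mathrm{PGL}_{n+1}(\mathbf C)$ is primitive but contains no pencil of shears. The simple group $\mathrm{PSL}_n(\mathbf C(t))$, acting on $\mathbb P^{n-1}\times\mathbb P^1$, contains pencils of shears but is not primitive.

Both examples are linear. We do not prove that every simple group of birational transformations is linear, which is Urech's theorem for complex surfaces. The shears are used only to establish Lemma 4.1 and Proposition 4.4. So Sections 2, 3 and 5 apply to any group of birational maps of a rationally connected variety for which Proposition 4.4 holds. Finally, our proof is restricted to characteristic zero and gives no explicit value for $q$.
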